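# Singular Equations with Harmonic Kernels for Random Dipolar Media: Absence of Anderson Localisation

Claude

*Autonomous unpublished manuscript*

**Summary.** We study a lattice of resonators with independent random frequencies, coupled by the dipole interaction, which decays like $|x|^{-d}$ in dimension $d\ge2$. Anderson and Levitov predicted that no amount of disorder localises such a system. We prove that the corresponding operator almost surely has no eigenvalues, provided that the frequencies have a density which is locally bounded below on $\mathbb R$ (for example, a Gaussian density of any variance). The dipoles may be aligned or randomly oriented, and the decay exponent is sharp. An equivalent reduction to a singular equation with a harmonic kernel also excludes finite-energy modes in random anisotropic resonant networks.

## 1 Introduction

We study the excitations of a lattice of resonators which have random frequencies and interact through their dipole fields. Mathematically, this is the spectral problem for $H=V+K$ in $\ell^2(\mathbb Z^d)$. Here $V$ is multiplication by independent, identically distributed variables, and $K_{xy}$ is a second derivative of the harmonic fundamental solution. For aligned dipoles in three dimensions,
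$$K_{xy}=\frac{1-3\cos^2\vartheta_{xy}}{4\pi|x-y|^3},\qquad x\ne y,$$
where $\vartheta_{xy}$ is the angle between $x-y$ and the dipole axis.

The case of *faster decay*, $|K_{xy}|\le C|x-y|^{-d-\varepsilon}$, is well understood at large disorder. There Aizenman & Molchanov [1] proved pure point spectrum.

The *critical decay* $|x-y|^{-d}$ was singled out by Anderson [2], who argued that transport should then always occur. Levitov [3] and Burin & Maksimov [4] predicted delocalisation for dipolar systems from the divergence of the number of resonances. See Aleiner et al [5] and Deng et al [6] for later physical and numerical work. Counting resonances is not a proof, because the medium may screen the interaction. Indeed, Deng et al [7] found localised states for slowly decaying kernels of one sign.

Rigorous delocalisation by resonances was developed by Aizenman & Warzel [8, 9], with applications to trees. Von Soosten & Warzel [10] obtained continuous spectrum for hierarchical operators with slowly decaying independent entries. These works do not cover the dipolar operator. To our knowledge, it has remained open whether this operator can have point spectrum.

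Our aim is to show that it cannot, at any energy and any strength of disorder (Theorem 5.1 and Corollaries 5.2–5.4). We assume that the single-site density is locally bounded below on the whole line, so compactly supported distributions are not covered. We do not decide whether the spectrum is absolutely or singular continuous.

In Lemma 3.1 we use a device of Chkadua, Mikhailov & Natroshvili [11]. They apply an anisotropic operator to a *localised harmonic parametrix*, and so replace a variable-coefficient equation by a singular integral equation with the bounded, direction-dependent symbol $A(\xi)/|\xi|^2$. In lattice form, this device gives the symbol of $K$ and recovers the known fact that $K$ is bounded. By Lemma 3.2, $K$ nevertheless couples distant regions equally strongly at all scales. A similar reduction, without localisation, turns a random network into an operator of the form $V+K$. The main new ingredients are a polylogarithmic bound for the resolvent restricted to regular sites (Theorem 4.2), and a contour argument which uses this bound to exclude screening.

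Section 2 states the problems and a criterion for continuous spectrum. Section 3 contains the reduction and the equivalence theorem. Section 4 is devoted to the resolvent, and Section 5 to the main theorem. Auxiliary facts are collected in the Appendix.

## 2 Formulation of the spectral problems

Let $\mathbb X=\mathbb Z^d\times\{1,\dots,\nu\}$. We call its elements *sites* and the sets $\mathbb Z^d\times\{k\}$ *layers*. The distance $|x-y|$ is that of the $\mathbb Z^d$-components. We write $\langle f,g\rangle=\sum_xf(x)g(x)$, without conjugation, and $\|\cdot\|$ for the $\ell^2$ norm and the operator norm. A principal submatrix of $B$ is denoted by $B_{SS}$.

Throughout, the variables $V_x$, $x\in\mathbb X$, are independent, with a common density $\varrho$ such that
$$\inf_{|v|\le t}\varrho(v)>0\quad\text{for every }t>0. \tag{2.1}$$
This condition is preserved when $V$ is multiplied by a positive constant. The operator $K$ is bounded, real and symmetric, and $H=V+K$ is self-adjoint on the domain of $V$.

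For $d\ge2$, let $P$ be the fundamental solution of the Laplace operator, $\Delta P=\delta$, so that
$$\partial_k\partial_lP(x)=\frac{\delta_{kl}|x|^2-d\,x_kx_l}{|\mathbb S^{d-1}|\,|x|^{d+2}},\qquad x\ne0.$$

**Problem D** (dipoles, $\nu=1$). *Let $\mathbf e_x$ be i.i.d. unit vectors in $\mathbb R^d$, independent of $V$ and possibly constant. Put $K_{xx}=0$ and $K_{xy}=(\mathbf e_x\cdot\partial)(\mathbf e_y\cdot\partial)P(x-y)$ for $x\neq y$. Find $E\in\mathbb R$ and $0\ne p\in\ell^2$ with $Hp=Ep$.*

For $\nu=d$, the sites are the edges of $\mathbb Z^d$, and $\nabla u(x,k)=u(x+e_k)-u(x)$.

**Problem N** (network, $\nu=d$). *Find $E\in\mathbb R$, a potential $u:\mathbb Z^d\to\mathbb C$ with $\nabla u\in\ell^2$, and a polarisation $0\ne p\in\ell^2$, such that*
$$(V-E)p=\nabla u,\qquad \nabla^*(\nabla u+p)=0. \tag{2.2}$$

When $E$ differs from all $V_x$, this is the equation $\nabla^*\mathbf a_E\nabla u=0$ with the anisotropic, sign-changing permittivity $\mathbf a_E=1+(V-E)^{-1}$.

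**Definition 2.1.** A translation-invariant operator $K$ is *critical* in a layer if there are $c_0,C_0>0$ with the following property. For all large $R$, there exist subsets $\Lambda_R',\Lambda_R''$ of the layer and functions $|f_R|\le1_{\Lambda_R'}$, $|g_R|\le 1_{\Lambda_R''}$ such that
$$R\le|x-y|\le C_0R\quad(x\in\Lambda_R',\ y\in\Lambda_R''),\qquad |\langle f_R,Kg_R\rangle|\ge c_0R^d. \tag{2.3}$$

Note that $\Lambda_R:=\Lambda_R'\cup\Lambda_R''$ has at most $CR^d$ sites.

For $z=E+i\eta$ with $\eta>0$, let $G=G(z)=(H-z)^{-1}$. This matrix is symmetric, and
$$\operatorname{Im}\langle\phi,G\phi\rangle=\eta\|G\phi\|^2\quad\text{for real }\phi. \tag{2.4}$$
Write $G_{yy}=(V_y-\sigma_y)^{-1}$. Then $\sigma_y(z)$ does not depend on $V_y$, and $\operatorname{Im}\sigma_y=\eta\|G\delta_y\|^2/|G_{yy}|^2$. If $V_y$ is replaced by $v$, the new resolvent $G'$ satisfies
$$G'_{yx}=\frac{G_{yx}}{G_{yy}(v-\sigma_y)},\qquad G'\delta_x=G\delta_x-(v-V_y)\,G'_{yx}\,G\delta_y. \tag{2.5}$$

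Introduce
$$\mathcal M_x(z)=|V_x|+\|G\delta_x\|+|G_{xx}|^{-1},\qquad \mathcal M^*_x(E)=\sup\{\mathcal M_x(z):\ |\operatorname{Re}z-E|\le2\operatorname{Im}z,\ 0<\operatorname{Im} z\le1\},$$
and let $\Pi_x=\{E:\ \mathcal M_x^*(E)<\infty\text{ almost surely}\}$. The next lemma combines the Simon–Wolff criterion [12] with a zero–one law due to Aizenman & Warzel [9].

**Lemma 2.2.** *If $\Pi_x$ has Lebesgue measure zero, then almost surely every eigenfunction of $H$ vanishes at $x$.*

*Proof.* By Fubini's theorem, for almost every $E$ all the functions $\sigma_y$ almost surely have finite non-tangential limits at $E$. Fix such an $E$. Let $\mu_x$ be the spectral measure of $\delta_x$, and put
$$\Gamma_x(E)=\int(t-E)^{-2}d\mu_x(t)=\lim_{\eta\downarrow0}\|G(E+i\eta)\delta_x\|^2 .$$
In the cone defining $\mathcal M^*_x(E)$ we have $|t-E|\le4|t-z|$ for real $t$. Hence, almost surely, $\mathcal M_x^*(E)<\infty$ if and only if $\Gamma_x(E)<\infty$.

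By (2.5), $G'\delta_x$ is an affine function of $(v-\sigma_y)^{-1}$. Suppose it stays bounded as $\eta\downarrow0$ for two values of $v$ different from $\sigma_y(E+i0)$. Then it stays bounded for all such values. So, up to null sets, the event $\{\Gamma_x(E)<\infty\}$ does not depend on $V_y$, for any $y$. By Kolmogorov's law, it has probability $0$ or $1$.

If $|\Pi_x|=0$, it follows that almost surely $\Gamma_x=\infty$ almost everywhere. Since $V_x$ has a density, Theorem A.1 shows that almost surely $\mu_x$ has no atoms. ∎

## 3 Reduction to singular equations and equivalence theorem

### 3.1 The localised parametrix and the dipolar operator

Let $A(\xi)=\sum a_{kl}\xi_k\xi_l$ be a real quadratic form. Put $K^A_{xy}=A(\partial)P(x-y)$ for $x\ne y$ in $\mathbb Z^d$, and $K^A_{xx}=0$. Boundedness of the symbol of $K^A$ is known; Costabel, Dauge & Nedaiasl [13] prove it by Ewald summation. The localised parametrix of [11] gives it directly.

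**Lemma 3.1.** *The operator $K^A$ has a bounded symbol, which satisfies, for some constant $\beta$,*
$$\widehat K(\xi)=A(\xi)/|\xi|^2+\beta+o(1),\qquad \xi\to0. \tag{3.1}$$

*Proof.* Let $\chi$ be smooth, supported in the open unit ball and equal to $1$ near the origin. Put $P_\chi=\chi P$. Then $\varphi=\delta-\Delta P_\chi$ belongs to $C_c^\infty$, has integral $1$, and satisfies $P-P_\chi=P*\varphi$.

The kernel of $K^A$ is the restriction to $\mathbb Z^d$ of the smooth function $A(\partial)(P-P_\chi)$. The Fourier transform of this function is $A(\xi)|\xi|^{-2}\hat\varphi(\xi)$, and by Poisson summation the symbol is its $2\pi\mathbb Z^d$-periodisation. Since $\hat\varphi$ decreases rapidly, the symbol is bounded, and the shifted terms have a sum which is continuous at $0$. ∎

**Lemma 3.2.** *Suppose that the compression of a translation-invariant operator $K$ to a layer has a symbol satisfying (3.1), where $A$ is not a multiple of $|\xi|^2$. Then $K$ is critical in that layer.*

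*Proof.* The function $A(\partial)P$ does not vanish identically outside the origin. Choose nonzero $f,g\in C_c^\infty(\mathbb R^d;[0,1])$, with supports at distance at least $1$, such that $A(\partial)P(x-y)$ has one strict sign on $\operatorname{supp}f\times\operatorname{supp}g$. Put $f_R=f(\cdot/R)$ and $g_R=g(\cdot/R)$.

Parseval's identity, Poisson summation and dominated convergence give
$$R^{-d}\langle f_R,Kg_R\rangle\to\frac1{(2\pi)^{d}}\int\overline{\hat f}\,\Big(\frac{A(\xi)}{|\xi|^2}+\beta\Big)\hat g\,d\xi=\iint f(x)\,A(\partial)P(x-y)\,g(y)\,dx\,dy .$$
The last integral is nonzero. ∎

### 3.2 Equivalent reduction of the network problem

Let $K^N=\nabla(\nabla^*\nabla)^{-1}\nabla^*$. This is the orthogonal projection onto square-summable gradients, and its null space consists of the fields with $\nabla^*p=0$.

**Theorem 3.3.** *(i) If $(E,u,p)$ solves Problem N, then $(V+K^N)p=Ep$.*

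*(ii) Conversely, let $0\ne p\in\ell^2$ satisfy $(V+K^N)p=Ep$. Then $-K^Np$ is a gradient $\nabla u$, and $(E,u,p)$ solves Problem N.*

*(iii) The operator $K^N$ is critical in every layer.*

*Proof.* The second equation in (2.2) means that $\nabla u=-K^Np$. With this substitution, the first equation becomes $(V+K^N)p=Ep$. This proves (i) and (ii).

In the $k$-th layer, the symbol is $|e^{i\xi_k}-1|^2/\sum_l|e^{i\xi_l}-1|^2=\xi_k^2/|\xi|^2+o(1)$. So (iii) follows from Lemma 3.2. ∎

### 3.3 The coupling at complex energies

**Lemma 3.4.** *Let $K$ be critical, and put $\Phi_R(z)=R^{-d}\,\mathbb E\langle f_R,G(z)g_R\rangle$. For every closed disc $\mathcal D$ of positive radius in the upper half-plane, there is $c_1>0$ such that $\max_{\mathcal D}|\Phi_R|\ge c_1$ for all large $R$.*

*Proof.* With $G_0=(V-z)^{-1}$, we have $G=G_0-G_0KG_0+G_0KGKG_0$. The supports of $f_R$ and $g_R$ are disjoint. Hence, uniformly in $R$,
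$$\Phi_R(i\eta)=-\big(\mathbb E(V_x-i\eta)^{-1}\big)^2R^{-d}\langle f_R,Kg_R\rangle+O(\eta^{-3}).$$
By (2.3), $|\Phi_R(i\eta)|$ is therefore bounded below for one large $\eta$, uniformly in $R$.

The functions $\Phi_R$ are analytic and bounded by $C/\operatorname{Im}z$. By Montel's theorem and the identity theorem, no subsequence tends to zero on $\mathcal D$. ∎

## 4 Analysis of the resolvent on regular sites

In this section $K$ is an arbitrary bounded real symmetric operator, and $z=E+i\eta$ with $0<\eta\le1$. Fix $M\ge2$. The constants $c,C>0$ depend only on $M$ and $\varrho$.

A site is *regular at $z$* if $\mathcal M_x(z)\le M$. Let $\mathcal R=\mathcal R(z)$ be the set of regular sites. For $x\in\mathcal R$,
$$M^{-1}\le|G_{xx}|\le M,\qquad|\sigma_x|\le M,\qquad\eta\le\operatorname{Im}\sigma_x\le M^4\eta. \tag{4.1}$$

For a finite set $S$, let $V^{S,v}$ be obtained from $V$ by replacing $V|_S$ with $v$. Independence gives, for every measurable $\Theta\ge0$,
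$$\mathbb E\,\Theta(V)=\mathbb E\int\Theta(V^{S,v})\prod_{x\in S}\varrho(v_x)\,dv. \tag{4.2}$$

Put $\psi_\eta(t)=\min(t,t^2/\eta)$. The following lemma is a resonance count in the spirit of [8, 9].

**Lemma 4.1.** *For every site $x$,*
$$\mathbb E\sum_y1_{\{x,y\in\mathcal R\}}\,\psi_\eta(|G_{xy}|)\le C.$$

*Proof.* Let $x,y\in\mathcal R$, $t=|G_{xy}|\le M$ and $s=\max(t,\eta)$. Replace $V_y$ by a value $v$ with $v-\operatorname{Re}\sigma_y\in[s,2s]$. Then $|v|\le3M$ and $s\le|v-\sigma_y|\le Cs$. By (2.5),
$$ct/s\le|G'_{yx}|\le M,\qquad\|G'\delta_x\|\le5M^3.$$
The admissible values of $v$ have probability at least $cs$, by (2.1). Since $t^2/s=\psi_\eta(t)$, formula (4.2) gives
$$\mathbb E\big[|G_{yx}|^2\,1_{\{\|G\delta_x\|\le5M^3\}}\big]\ge c\,\mathbb E\big[1_{\{x,y\in\mathcal R\}}\psi_\eta(|G_{xy}|)\big].$$
The sum of the left-hand sides over $y$ is at most $25M^6$. ∎

Given a finite set $\Lambda$ and a parameter $L$, define
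$$\mathcal G=\mathcal G(z)=\Big\{x\in\Lambda\cap\mathcal R:\ \sum_{y\in\mathcal R}\psi_\eta(|G_{xy}|)\le L^2\Big\}.$$
By Lemma 4.1 and Markov's inequality,
$$\mathbb P(x\in\mathcal R\setminus\mathcal G)\le CL^{-2},\qquad x\in\Lambda. \tag{4.3}$$

**Theorem 4.2.** *There is $L_0=L_0(M,\varrho)$ such that, if $L\ge L_0$, $|\Lambda|\le e^L$ and $e^{-L}\le\eta\le1$, then*
$$\mathbb P\big(\|G_{\mathcal G\mathcal G}\|>L^{20}\big)\le e^{-L}.$$

It will be important that the exponent $20$ does not depend on $M$.

*Proof.* We show that a large norm yields a sparse source whose field is large on many regular sites. These sites can be tuned to resonance in very many ways, whereas (2.4) limits the number of resonant sites in a large field. There are four steps.

Put $B=G_{\mathcal G\mathcal G}$. In Steps 1 and 2 we fix a configuration with $\lambda:=\|B\|>L^{20}$.

Write $B=B'+B''$, where $B'$ contains the entries of modulus at most $\eta L^{-2}$. By (4.1), $B'$ has zero diagonal. The definition of $\mathcal G$ gives
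$$\sum_y|B'_{xy}|^2\le\eta L^2,\qquad\sum_y|B''_{xy}|\le L^4. \tag{4.4}$$
Consequently $\|B'\|\le2\lambda$, and each row of $B''$ has at most $L^6/\eta$ nonzero entries.

**Step 1.** We construct the sparse source.

By Lemma A.3 and the symmetry of $B$, there are nonempty sets $Y,Y'\subset\mathcal G$ with $|Y|\le|Y'|=:N$ such that $u=B1_Y$ satisfies
$$\sum_{Y'}|u|\ge cbN/L,\qquad\sum_{Y'}|u|^2\le b^2N,\qquad\text{where } b:=\lambda(|Y|/N)^{1/2}.$$
By the Cauchy–Schwarz and Chebyshev inequalities, at least $cN/L^2$ points of $Y'$ satisfy $cb/L\le|u|\le CLb$.

We now use Maurey's method of random sampling. Let $F\subset Y$ contain each point independently with probability $q=\eta\lambda^{-3/2}$, and put $h=G1_F$. Clearly $\mathbb E_F|F|\le qN$. From (4.4) and (2.4), respectively,
$$\mathbb E_F\sum_{Y'}|h-qu|\le L\,(q\eta N|Y|)^{1/2}+2qL^4|Y|\le3L^{-4}qbN,$$
$$\mathbb E_F\,\eta\|h\|^2\le q\eta M^2|Y|+q^2\lambda|Y|\le CL^{-10}(qb)^2N.$$
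Fix a set $F$ for which all three quantities are at most four times these bounds.

For large $L$, at least $cN/L^2$ points of $Y'$ then satisfy $cqb/L\le|h|\le CLqb$. Divide this range into $O(\log L)$ dyadic intervals. We obtain a number $a\ge cqb/L$ and a set $U\subset\mathcal G$ with $n:=|U|\ge NL^{-3}$ such that
$$a\le|h|\le2a\ \text{ on }U,\qquad\eta\|h\|^2\le C_1L^{-5}a^2n. \tag{4.5}$$

Put $r=\eta/(\lambda L)$ and $m=\lceil rn/2\rceil$. The set $F$ is nonempty, so $1\le|F|\le4qN\le4L^{-6}rn$. Therefore
$$L\le m\le\eta nL^{-5},\qquad|F|\le m/L,\qquad n\le|\Lambda|. \tag{4.6}$$

**Step 2.** We find many weakly interacting subsets of $U$.

Call $S\subset\Lambda\cap\mathcal R$ *admissible* if $|S|=m$, if $a\le|h|\le2a$ on $S$, and if the off-diagonal part of $G_{SS}$ has norm at most $C_2\eta/L$. The constant $C_2$ is fixed below.

Let $\tilde S\subset U$ contain each point independently with probability $r$. Apply Theorem A.2 to the real and imaginary parts of $B'_{UU}$. By (4.4),
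$$\mathbb E_{\tilde S}\|B'_{\tilde S\tilde S}\|\le C\big(\eta L^{-1}+(r\eta L^3)^{1/2}+r\lambda\big)\le C\eta/L.$$
Consider the points of $\tilde S$ which are joined to another point of $\tilde S$ by a nonzero entry of $B''$. Their expected number is at most $rn\cdot rL^6/\eta\le rnL^{-15}$. Moreover, $\mathbb E_{\tilde S}|\tilde S|=rn\ge L^6/4$.

Delete these points from $\tilde S$. By the inequalities of Markov and Chebyshev, if $C_2$ is large enough, the remaining set contains an admissible subset with probability at least $1/2$. A given set of $m$ points lies in $\tilde S$ with probability $r^m$. Hence the number of admissible sets is at least
$$\tfrac12r^{-m}\ge\tfrac12\big(n/2m\big)^m. \tag{4.7}$$

For a deterministic triple $(F,n,m)$ satisfying (4.6), define the event $\mathcal E(F,n,m)$ as follows: for $h=G1_F$ and some $a>0$, the second inequality in (4.5) holds and there are at least $\frac12(n/2m)^m$ admissible sets. We have shown that $\{\lambda>L^{20}\}$ is contained in the union of these events.

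**Step 3.** We tune an admissible set to resonance.

Fix $(F,n,m)$ and put $k=\lfloor\eta nL^{-4}\rfloor\ge m$. For any configuration $V$, let $Z(V)$ consist of the $k$ sites of $\Lambda$ where $|G1_F|$ is largest, with ties resolved by a fixed ordering.

Let $V\in\mathcal E(F,n,m)$, and let $S$ be admissible. Choose any $v_x\in[\operatorname{Re}\sigma_x,\operatorname{Re}\sigma_x+\eta]$, $x\in S$. We claim that
$$|S\setminus Z(V^{S,v})|\le m/L. \tag{4.8}$$

Let $G'$ be the new resolvent, $h'=G'1_F$, and $T=\operatorname{diag}(v_x-V_x)_{x\in S}$. Then $\|T\|\le M+1$, and the resolvent identity gives
$$(1+G_{SS}T)\,h'_S=h_S.$$
The diagonal part $D$ of this matrix has entries $G_{xx}(v_x-\sigma_x)$. By (4.1), their moduli lie between $c\eta$ and $C\eta$. The off-diagonal part has norm at most $C\eta/L$. The Neumann series therefore yields
$$\|h'_S\|\le Ca\sqrt m/\eta,\qquad\|h'_S-D^{-1}h_S\|\le Ca\sqrt m/(\eta L).$$
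Thus $|h'|\ge ca/\eta$ at all but $Cm/L^2\le m/L$ points of $S$.

On the other hand, (2.4), (4.5) and (4.6) give
$$\eta\|h'\|^2=\eta\|h\|^2-\operatorname{Im}\langle h_S,Th'_S\rangle\le C_1L^{-5}a^2n+Ca^2m/\eta\le CL^{-5}a^2n.$$
So at most $C\eta nL^{-5}\le k$ sites have $|h'|\ge ca/\eta$. Those in $\Lambda$ all belong to $Z(V^{S,v})$, which proves (4.8).

**Step 4.** We count in two ways.

In any configuration, the number of sets $S\subset\Lambda$ with $|S|=m$ and $|S\setminus Z|\le m/L$ is at most
$$(|\Lambda|+1)^{m/L}\sum_{l\le m}\binom kl\le(2e)^m(ek/m)^m.$$
The values $v$ in Step 3 have probability at least $(c\eta)^m$. By (4.2), (4.7) and (4.8), the expectation of the same number is at least
$$\tfrac12(n/2m)^m(c\eta)^m\,\mathbb P(\mathcal E(F,n,m)).$$
Hence $\mathbb P(\mathcal E(F,n,m))\le(CL^{-4})^m$.

For each $m$, there are at most $e^L$ values of $n$ and at most $(2e)^m$ sets $F$. Summation over $m\ge L$ gives a total probability of at most $e^{-L}$ when $L$ is large. ∎

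## 5 Absence of eigenvalues

**Theorem 5.1.** *Let $K$ be bounded, real, symmetric and translation invariant, and let (2.1) hold. If $K$ is critical in a layer, then almost surely every eigenfunction of $H$ vanishes on that layer.*

*Proof.* For $x$ in the layer, the set $\Pi=\Pi_x$ does not depend on $x$. By Lemma 2.2, it suffices to show that $|\Pi|=0$. Suppose that $|\Pi|>0$.

Lemma 4.1 will make the coupling small near the real axis, while Lemma 3.4 makes it large at an interior point. We compare the two by a matrix version of the sawtooth construction of Lusin and Privalov (see Garnett [14]). Below, $C$ is independent of $M$ and $L$, while $C_M$ may depend on $M$. The proof has four steps.

**Step 1.** We choose the energy window and the scale.

Take an interval $I=[l,l+1]$, $l\in\mathbb Z$, with $|\Pi\cap I|>0$. For a dyadic interval $Q\subset I$, let $W_Q=Q+i[|Q|/2,|Q|]$, and let $z_Q$ be the centre of this box. Let $\omega_z$ denote harmonic measure in the upper half-plane, and put $\epsilon=10^{-3}$.

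By Fatou's theorem, there is a closed disc $\mathcal D$, lying in the interior of some box $W_{Q_*}$, on which $\omega_z(\Pi\cap I)\ge1-\epsilon$. Let $c_1$ be given by Lemma 3.4 for this disc.

Fix $M$. Let $L$ be a large integer, and put $\eta_0=2^{-L}$. From now on we use only the intervals with $|Q|\ge2\eta_0$. They form $L$ generations. Their boxes tile the rectangle $I+i[\eta_0,1]$ and have total perimeter $3L$.

Integrate the bound of Lemma 4.1 over the bottom side of the rectangle. Consider the annuli $\{R\le|x-y|\le C_0R\}$ with $R=2^j$ and $L/(4d)\le j\le L/(2d)$. They have bounded overlap, so one of them contributes at most $C_M/L$. Fix this $R$ and put $\Lambda=\Lambda_R$, so that $|\Lambda|\le CR^d\le e^L$.

We have $t\le\psi_\eta(t)+\eta$ and $\eta_0R^d\le2^{-L/2}$. Translation invariance then gives
$$\mathbb E\int_{I+i\eta_0}\ \sum_{x\in\Lambda_R',\,y\in\Lambda_R''}1_{\{x,y\in\mathcal R(z)\}}|G_{xy}(z)|\,|dz|\le C_MR^d/L. \tag{5.1}$$
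Choose $z_*\in\mathcal D$ with $|\Phi_R(z_*)|\ge c_1$.

**Step 2.** We define the active sites.

If $\|G_{\mathcal G\mathcal G}\|\le L^{20}$ at $z_Q$, let $\mathcal A_Q$ consist of those $x\in\mathcal G(z_Q)$ which are regular at every point of $W_Q$. Otherwise put $\mathcal A_Q=\emptyset$.

Write $\mathcal A=\mathcal A_Q$. By (2.4), $\operatorname{Im}z_Q\,\|G(z_Q)1_{\mathcal A}\|^2\le L^{20}$. For $z\in W_Q$ we have $|z-z_Q|\le2\min(\operatorname{Im}z,\operatorname{Im}z_Q)$. The resolvent identity gives first $\|G(z)1_{\mathcal A}\|\le3\|G(z_Q)1_{\mathcal A}\|$, and then
$$\|G(z)_{\mathcal A\mathcal A}\|\le7L^{20},\qquad z\in W_Q. \tag{5.2}$$

For $x\in\Lambda$, put
$$\mathcal B_x=(\mathbb R\setminus I)\cup\bigcup\{Q:\ x\notin\mathcal A_Q\},\qquad\Lambda^\circ=\{x\in\Lambda:\ \omega_{z_*}(\mathcal B_x)\le2\epsilon\}.$$
If $E\in Q$, then $W_Q$ lies in the cone defining $\mathcal M_x^*(E)$. Hence (4.3) and Theorem 4.2 show that, for almost every $E\in I$,
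$$\mathbb P(E\in\mathcal B_x)\le\mathbb P(\mathcal M_x^*(E)>M)+L\,(C_ML^{-2}+e^{-L}).$$
Put $\gamma(M)=\int_{\Pi\cap I}\mathbb P(\mathcal M^*_x(E)>M)\,dE$. By the definition of $\Pi$, $\gamma(M)\to0$ as $M\to\infty$.

If $x\notin\Lambda^\circ$, then $\omega_{z_*}(\mathcal B_x\cap\Pi\cap I)\ge\epsilon$. So Markov's inequality gives
$$\mathbb P(x\notin\Lambda^\circ)\le C\gamma(M)+C_M/L. \tag{5.3}$$

**Step 3.** We introduce analytic weights and apply Cauchy's formula.

Let $\theta_x$ be an analytic function in the upper half-plane with
$$|\theta_x(z)|=L^{-100\,\omega_z(\mathcal B_x)}\le1.$$
Elementary geometry gives $\omega_z(Q)\ge1/4$ on $W_Q$. It also gives $\omega_z(\mathbb R\setminus I)\ge1/2$ on the top and lateral sides of the rectangle. Therefore
$$|\theta_x(z)|\le L^{-25}\quad\text{on these three sides, and on }W_Q\text{ whenever }x\notin\mathcal A_Q. \tag{5.4}$$
The first of these geometric facts also shows that $\Lambda^\circ\subset\mathcal A_{Q_*}$.

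Define
$$f^z(x)=L^{-200\epsilon}\,\frac{\theta_x(z)}{\theta_x(z_*)}\,1_{\Lambda^\circ}(x)f_R(x),$$
and define $g^z$ in the same way from $g_R$. These vectors are analytic in $z$, and $|f^z(x)|,|g^z(x)|\le|\theta_x(z)|$. Put
$$\Psi_Q(z)=\big\langle1_{\mathcal A_Q}f^z,\ G(z)\,1_{\mathcal A_Q}g^z\big\rangle .$$
Since $z_*$ lies in exactly one box, Cauchy's formula gives
$$2\pi i\,\Psi_{Q_*}(z_*)=\sum_Q\oint_{\partial W_Q}\frac{\Psi_Q(z)}{z-z_*}\,dz. \tag{5.5}$$
On all these contours, $|z-z_*|$ is bounded below independently of $M$ and $L$.

Consider a segment common to two boxes $W_Q$ and $W_{Q'}$. It is traversed in opposite directions, so it contributes the difference $\Psi_Q-\Psi_{Q'}$. Compare each of the two functions with the same expression formed with $\mathcal A_Q\cap\mathcal A_{Q'}$. Every term in the difference contains a site which is inactive in one of the two boxes. By (5.2) and (5.4),
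$$|\Psi_Q-\Psi_{Q'}|\le CL^{20}L^{-25}R^d$$
on the segment. The same bound holds for $|\Psi_Q|$ on the top and lateral sides of the rectangle.

All these segments together contribute at most $CL^{-4}R^d$ to (5.5). The expected contribution of the bottom side is controlled by (5.1). Hence
$$\mathbb E|\Psi_{Q_*}(z_*)|\le C_MR^d/L. \tag{5.6}$$

**Step 4.** We derive the contradiction.

By construction,
$$\Psi_{Q_*}(z_*)=L^{-2/5}\big\langle1_{\Lambda^\circ}f_R,\ G(z_*)\,1_{\Lambda^\circ}g_R\big\rangle .$$
Since $\|G(z_*)\|\le C$, removing the factors $1_{\Lambda^\circ}$ changes the last pairing by at most $C(|\Lambda|\,|\Lambda\setminus\Lambda^\circ|)^{1/2}$. From (5.3) and (5.6) we obtain
$$c_1\le|\Phi_R(z_*)|\le C_ML^{-3/5}+C\big(\gamma(M)+C_M/L\big)^{1/2}.$$
Let $L\to\infty$ and then $M\to\infty$. This gives $c_1\le0$, which is impossible. ∎

Lemmas 3.1 and 3.2 and Theorem 5.1 imply the following assertion.

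**Corollary 5.2.** *Let $d\ge2$, let (2.1) hold, and let $A$ be a real quadratic form which is not a multiple of $|\xi|^2$. Then $H=V+K^A$ almost surely has purely continuous spectrum. In particular, by the RAGE theorem, almost surely*
$$\lim_{T\to\infty}\frac1T\int_0^T\|1_\Lambda e^{-itH}\phi\|^2\,dt=0$$
*for every $\phi\in\ell^2$ and every finite set $\Lambda$.*

The choice $A(\xi)=(\mathbf e\cdot\xi)^2$ corresponds to aligned dipoles. Random orientations require only small changes.

**Corollary 5.3.** *Let $d\ge2$ and let (2.1) hold. For any law of the orientations, Problem D almost surely has no solution.*

*Proof.* Applied to each $\partial_k\partial_lP$, Lemma 3.1 bounds $\|K\|$ by a deterministic constant. The constants in Section 4 do not depend on $K$, so the results of that section hold conditionally on the orientations.

Choose a unit vector $\mathbf b$ with $\mathbf b'=\mathbb E[(\mathbf e_x\cdot\mathbf b)\,\mathbf e_x]\ne0$. Take $f_R,g_R$ from Lemma 3.2 for $A(\xi)=(\mathbf b'\cdot\xi)^2$, and multiply both by $\mathbf e_x\cdot\mathbf b$. The new functions satisfy $|\mathbb E\langle f_R,Kg_R\rangle|\ge c_0R^d$, which is all that the proof of Lemma 3.4 needs.

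The proof of Theorem 5.1 uses translation invariance only in law. It therefore applies once we know that the sets $\Pi_x$, defined conditionally on the orientations, coincide with one deterministic set up to null sets.

Suppose that $K_{xy}\ne0$. Then $G_{xy}(i\eta)\sim K_{xy}\eta^{-2}$ as $\eta\to\infty$. So $G_{xy}$, like $G_{yy}$, has finite nonzero boundary values almost everywhere (see the Appendix). For almost every $E\in\Pi_x$, both $G\delta_x$ and $G'\delta_x$ in (2.5) stay bounded as $\eta\downarrow0$, for almost every $(V,v)$. Hence $G\delta_y$ stays bounded too. By symmetry, $\Pi_x=\Pi_y$ up to a null set.

Now take any $x,x'$, and let $\mathbf e$ lie in the support of the law of the orientations. The functions $(\mathbf e_x\cdot\partial)(\mathbf e\cdot\partial)P$ and $(\mathbf e_{x'}\cdot\partial)(\mathbf e\cdot\partial)P$ are both nonzero on some open cone. Almost surely, every open cone contains infinitely many sites $y$ with $\mathbf e_y$ in any prescribed neighbourhood of $\mathbf e$. Thus $K_{xy}K_{x'y}\ne0$ for some $y$.

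All the sets $\Pi_x$ therefore coincide up to null sets. Their common value is invariant under shifts of the orientations, so it is deterministic by ergodicity. ∎

Finally, the equivalence Theorem 3.3 and Theorem 5.1 give the result for networks.

**Corollary 5.4.** *Let $d\ge2$ and let (2.1) hold. Then Problem N almost surely has no solution.*

**Remark 5.5.** The decay exponent $d$ cannot be increased. If the dipolar kernel is multiplied by $|x-y|^{-\varepsilon}$, $\varepsilon>0$, then the spectrum is pure point for Gaussian disorder of large variance [1]. Boundedness of $K$ enters our proof through Lemma 3.4. It fails for the kernels of one sign studied in [7].

## Appendix: Auxiliary results

We use the following classical fact (see Garnett [14]). An analytic function with positive imaginary part in the upper half-plane has finite non-tangential limits almost everywhere. A linear combination of such functions either vanishes identically or has nonzero limits almost everywhere. By polarisation, this applies to $G_{xy}$.

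**Theorem A.1** (Simon & Wolff [12]). *Let $H$ be self-adjoint, and let $\mu$ be the spectral measure of a unit vector $\phi$. Suppose that $\int(t-E)^{-2}d\mu(t)=\infty$ for almost every $E$. Let $\mathsf P$ be the orthogonal projection onto $\phi$. Then, for almost every $s\in\mathbb R$, the spectral measure of $\phi$ for $H+s\mathsf P$ has no atoms.*

**Theorem A.2** (Tropp [15], Theorem 1.1). *Let $B$ be a real symmetric $n\times n$ matrix with zero diagonal, $n\ge2$. Let $S$ contain each index independently with probability $r$. Then, with an absolute constant $C$,*
$$\mathbb E\|B_{SS}\|\le C\Big(\log n\,\max_{x,y}|B_{xy}|+\sqrt{r\log n}\,\max_x\|B\delta_x\|+r\|B\|\Big).$$

**Lemma A.3** (cf. Bollobás & Nikiforov [16]). *For every complex $n\times n$ matrix $B$, there are nonempty index sets $Y,Y'$ such that*
$$|\langle1_{Y'},B1_Y\rangle|\ge\frac{\|B\|\,(|Y|\,|Y'|)^{1/2}}{16\,(1+\log n)}.$$

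*Proof.* A complex unit vector is a combination, with coefficients $\pm1,\pm i$, of four nonnegative vectors of norm at most $1$. Order the entries of such a vector $w$ decreasingly, and put $w_{n+1}=0$. Then $w=\sum_j(w_j-w_{j+1})1_{\{1,\dots,j\}}$, and
$$\sum_j(w_j-w_{j+1})\sqrt j=\sum_jw_j\big(\sqrt j-\sqrt{j-1}\big)\le(1+\log n)^{1/2}.$$
Apply this decomposition to both unit vectors in a pairing which attains $\|B\|$. ∎
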